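# Rational curves on projective hyperkähler manifolds: existence and Zariski density

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every projective hyperkähler manifold with $b_2\ge5$ contains an ample uniruled divisor. If $b_2\ge 8$, or if the manifold is of generalized Kummer type, it contains infinitely many uniruled prime divisors. In particular, rational curves are Zariski dense on every projective hyperkähler manifold of known deformation type.

## 1. Introduction

A *hyperkähler manifold* is a simply connected compact Kähler manifold $X$, of dimension $2n$, whose holomorphic 2-forms are spanned by a symplectic form $\sigma$. A projective hyperkähler manifold is expected to contain rational curves, and even a Zariski dense set of them. To my knowledge, the best previous results are the following.

* **K3 surfaces.** Existence is due to Bogomolov and Mumford. Zariski density was proved by Chen–Gounelas–Liedtke [CGL], completing [BT, BHT, LL]. The proof uses reduction modulo $p$.
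* **$K3^{[n]}$ and generalized Kummer type.** Mongardi–Pacienza [MP], building on [CMP], proved that ample uniruled divisors exist. Beri–Mongardi–Pacienza [BMP] obtained infinitely many uniruled divisors, except on varieties defined over $\overline{\mathbb Q}$ whose Picard number is one or maximal.
* **O'Grady's types.** Existence was known for certain polarizations of OG10 [Be] and for the singular analogue of OG6 [BG].

For an arbitrary deformation type, even the existence of one rational curve was open.

**Theorem A.** *Let $X$ be a projective hyperkähler manifold with $b_2\ge5$. Every ample divisor on $X$ has a multiple that is linearly equivalent to a sum of uniruled prime divisors.*

**Theorem B.** *Let $X$ be a projective hyperkähler manifold with $b_2\ge8$, or of generalized Kummer type. Then $X$ contains infinitely many uniruled prime divisors. The same holds whenever $b_2=7$, except possibly if $\mathrm{NS}(X)$ is anisotropic of rank $4$.*

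Theorem B covers all known deformation types, with no condition on the Picard number or the field of definition.

**Method.** We follow the strategy by which Mongardi–Onorati [MO] classified Lagrangian fibrations and wall divisors on OG10. Monodromy and Eichler's criterion move a class to a special manifold where the geometry is visible, and deformation carries the conclusion back. We apply this to *positive* classes, starting from the singular fibres of two Lagrangian fibrations. The gluing of curves is modelled on the rigidifiers of [BHT, LL] and the regenerations of [CGL, MP].

The main new tool is Theorem 6.1: divisors ruled by curves of degree $d$ hardly move under deformations of size $o(d^{-3/2})$. Combined with Dirichlet approximation of the period, it replaces reduction modulo $p$.

## 2. Results used

Throughout, $b_2\ge5$. Let $q$ be the Beauville–Bogomolov form, with $q(x)=q(x,x)$. We use it to identify $H_2(X,\mathbb Q)$ with $H^2(X,\mathbb Q)$. Fix a connected component $\mathfrak M$ of the moduli space of $\Lambda$-marked manifolds, with monodromy group $\Gamma$.

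**(T1) Torelli** [Ve, Ma]. The period map on $\mathfrak M$ is surjective, and manifolds with the same period are bimeromorphic. The group $\Gamma$ has finite index in $O(\Lambda)$. For $\beta\in\Lambda_{\mathbb Q}$ with $q(\beta)>0$, the locus $\mathfrak M_\beta$ where $\beta$ is ample is nonempty and connected.

Hence the members of $\mathfrak M_\beta$ are the fibres of a versal polarized family over a smooth irreducible variety $T_\beta$, an open part of a Hilbert scheme. A *generic member* is the fibre over a point that is generic over a countable field of definition. Generic members have Picard number one and are conjugate under $\operatorname{Aut}(\mathbb C)$.

**(T2) Walls** [Mo, AV1, AV2]. The Kähler cone is a chamber cut out of the positive cone by hyperplanes $x^\perp$. Here $x$ runs over certain integral $(1,1)$-classes with $-w_0\le q(x)<0$, and $w_0$ depends only on $\mathfrak M$. Up to Hodge monodromy, every chamber is the Kähler cone of a birational model.

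A *plane* is a primitive sublattice $\Pi\subset\Lambda$ of signature $(1,1)$. It is *wall-free* if it has no vector with $-w_0\le q<0$. If $\mathrm{NS}(X)$ is wall-free, the Kähler cone is the whole positive cone.

**(T3) SYZ** (Engel–Mauri [EM, Theorem 1.2], and independently [OA]). A multiple of a nonzero nef isotropic class defines a Lagrangian fibration. For the known deformation types this was proved earlier, for OG10 in [MO]. The fibration is equidimensional, and all components of its fibres are isotropic [Mat].

**(T4) Reflections** [Ma, §6]. For projective $X$, the reflections in prime exceptional divisors lie in $\Gamma$. The group $W(X)$ that they generate is normalized by $\operatorname{Bir}(X)$, and the two groups together have finite-index image in $O(\mathrm{NS}(X))$.

**(T5) Ran's estimate** (see [CMP, §3]). Every component of the space of genus $0$ stable maps of class $\beta\neq0$ over $\operatorname{Def}(X)$ has dimension at least $\dim\operatorname{Def}(X)+2n-3$. It maps into the smooth hypersurface $\operatorname{Hdg}(\beta)$ on which $\beta$ remains a Hodge class.

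## 3. Trees and necklaces

### Rulings and junctions

Let $X$ be projective and let $E\subset X$ be a uniruled prime divisor. The restriction of $\sigma$ to a hyperplane has one-dimensional kernel. On a resolution of $E$, the form $\sigma$ comes from the base of the maximal rationally connected fibration. Hence the fibres of that fibration are curves.

We obtain a $\mathbb P^1$-bundle $\pi:P_E\to B_E$ and a birational morphism $j:P_E\to E$ with $j^*\sigma=\pi^*\sigma_E$. After shrinking, $(B_E,\sigma_E)$ is smooth and symplectic of dimension $2n-2$. Then $j$ is quasi-finite, so $P_E$ is open in the normalization of $E$. We call the fibres of $\pi$ *rulings* and denote their class by $r_E$.

For $\alpha\in H^{1,1}(X)$ we have
$$q(E,\alpha)=c\int_E\alpha\,(\sigma\bar\sigma)^{n-1}=c'\,(\alpha\cdot r_E),\qquad c,c'>0.$$
So $r_E$ is a positive multiple of $[E]$. Let $\mathcal R(X)$ be the monoid generated by the classes $r_E$.

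Fix a countable algebraically closed field of definition $k$ for $X$. Since $X$ is not uniruled, only finitely many $E$ have rulings of a given degree. So all the $E$ are defined over $k$, and we choose the $P_E$ over $k$. Put $P=\bigsqcup P_E$. A ruling is *generic* if it lies over a $k$-generic point of $B_E$.

Call a subvariety of dimension at most $2n-2$ *null* if $\sigma^{n-1}$ vanishes on it. A generic ruling meets no null $k$-subvariety, because the preimage of such a subvariety cannot dominate $B_E$. The complement of $P_E$ in the normalization has null image in $X$.

A *junction* is a pair $(p,p')$ of distinct points of $P$ such that $j(p)=j(p')$ and $p$ lies on a generic ruling. Let $E,E'$ be the two divisors involved, possibly equal. The $k$-closure $Z$ of $j(p)$ lies in $\operatorname{Sing}(E\cup E')$ and is not null, so it is a component of dimension $2n-2$. It follows that $p'$ also lies on a generic ruling. By generic smoothness:

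$(*)$ Near $p$ and near $p'$, the set $j^{-1}(Z)$ is a section of $\pi$, and $j$ maps it isomorphically onto the germ of $Z$.

If $E\ne E'$ and $q(E,E')>0$, every generic ruling of $E$ meets $E'$, and so has a junction with a ruling of $E'$.

### Trees

A *tree* is a genus $0$ stable map assembled from generic rulings, with repetitions allowed, by two operations:

* gluing two rulings along a junction;
* attaching three rulings to a contracted $\mathbb P^1$, at three distinct points of $P$ with the same image in $X$.

**Lemma 3.1.** *Let $u$ be a tree of class $\beta$.*

*(a) Near $u$, the stable maps to $X$ have the same shape as $u$. They are parametrized by an open subset of $B_E$, through any one of their rulings.*

*(b) Every component $\mathcal M$ of the germ at $u$ of the space of stable maps over $\operatorname{Def}(X)$ is open over $\operatorname{Hdg}(\beta)$, with fibres of dimension $2n-2$. The evaluation map of its universal curve is finite near each non-nodal point of a ruling of $u$.*

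*Proof.* (a) A component of $\overline M_0(X,\beta)$ through $u$ is defined over $k$. Each non-contracted component of its universal curve sweeps out a proper irreducible $k$-subvariety of $X$. This subvariety contains a generic ruling of some $E$, so it equals $E$.

Take a general one-parameter deformation of $u$. After base change, each non-contracted component of the general fibre closes up to a normal surface. The map from this surface to $E$ lifts to the normalization of $E$. Its central fibre is a connected subcurve of the domain of $u$. This subcurve cannot contain two rulings, since the lift would then identify the two points of a junction.

So each non-contracted component maps isomorphically onto a nearby ruling. By $(*)$, a ruling has exactly one possible gluing point near each original one, and this point determines the neighbouring rulings. This proves (a).

(b) By (T5), $\dim\mathcal M\ge\dim\operatorname{Hdg}(\beta)+2n-2$. By (a), the central fibre has dimension $2n-2$. This gives the first claim. Finiteness can be checked on the central fibre, where the evaluation map is $j$. ∎

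**Lemma 3.2.** *(a) Suppose an irreducible family of genus $0$ stable maps of class $\beta$ sweeps out a divisor in $X$. Then every non-contracted component of a generic member covers a generic ruling. In particular $\beta\in\mathcal R(X)$.*

*(b) If one member of $\mathfrak M_\beta$ has a tree of class $\beta$, then $\beta\in\mathcal R(X)$ for all $X\in\mathfrak M_\beta$.*

*Proof.* (a) After base change and shrinking, the universal curve is a union of $\mathbb P^1$-bundles glued along sections. On each bundle, $\sigma$ is pulled back from a 2-form on the base, and the gluing shows that this form is the same for all the bundles. It has rank at least $2n-2$, because one bundle sweeps out a divisor. So every non-contracted bundle has an evaluation map of rank at least $2n-1$, and sweeps out a uniruled divisor.

(b) By Lemma 3.1, stable maps of class $\beta$ sweep out a divisor in a generic member. By properness and semicontinuity of fibre dimension, they do so in every fibre over $T_\beta$. Apply (a). ∎

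### Necklaces

A *chain* is a sequence of generic rulings $R_i$ with points $x_i\neq y_i$ on $R_i$, such that each $(y_i,x_{i+1})$ is a junction.

Define a directed graph $\mathcal G$ whose vertices are the $\operatorname{Aut}(\mathbb C/k)$-orbits of points occurring in junctions. Draw an arrow $x\to x'$ if the ruling through $x$ contains a point $y\ne x$ such that $(y,x')$ is a junction. The class of the arrow is the class of that ruling. Walks in $\mathcal G$ lift to chains. The junctions among a given finite set of divisors span a finite subgraph.

A *necklace* is a closed walk in $\mathcal G$, and its class is the sum of the classes of its arrows. It is *pure* if these classes are all proportional. A necklace unrolls to a two-sided infinite chain, and each period of this chain is a tree with the class of the necklace.

**Lemma 3.3.** *Suppose $X$ has pure necklaces of non-proportional ample classes $\beta_1,\beta_2$. Then $X$ has a tree of class $\beta_1+\beta_2$. Moreover, every rational ray strictly between $\beta_1$ and $\beta_2$ contains the class of a necklace.*

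*Proof.* Unroll the necklaces to chains $(R_i,x_i,y_i)$ and $(R'_i,x'_i,y'_i)$. Since $q(\beta_1,\beta_2)>0$, after conjugating the second chain there is a junction $(p,p')\in R_0\times R_0'$.

Take one period of the first chain, beginning or ending with $R_0$, chosen so that $p$ is not a node. Do the same for the second chain, and glue along $(p,p')$. This gives the tree.

Put $p^-=p$ if $p\neq x_0$, and $p^-=y_{-1}$ otherwise. Put $p^+=p$ if $p\ne y_0$, and $p^+=x_1$ otherwise. Define $p'^{\pm}$ in the same way. These four points have the same image in $X$, and primed and unprimed points lie on different divisors. So $(p^-,p'^+)$ and $(p'^-,p^+)$ are junctions.

They give walks from each necklace to the other. Hence there is a closed walk meeting both necklaces, with class $\gamma\in\mathbb Q\beta_1+\mathbb Q\beta_2$. Every class $a\gamma+b_1\beta_1+b_2\beta_2$ with integers $a\ge1$ and $b_i\ge0$ is then the class of a necklace. Choosing $a$ with $a\gamma\in\mathbb Z\beta_1+\mathbb Z\beta_2$ gives the second claim. ∎

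Call a positive class $\beta$ *good* if a generic member of $\mathfrak M_\beta$ has a necklace. This depends only on the $\Gamma$-orbit of the ray of $\beta$. It is also invariant under $\beta\mapsto-\beta$. Indeed, $X$ and its complex conjugate lie on a common twistor line, and conjugation exchanges $\mathfrak M_\beta$ and $\mathfrak M_{-\beta}$.

**Lemma 3.4.** *If some $X\in\mathfrak M_\beta$ has a necklace of class $\beta$, then $\beta$ is good.*

*Proof.* Take a chain $u$ of $a$ periods. Deform each period separately over $\operatorname{Hdg}(\beta)$ by Lemma 3.1, and require consecutive periods to keep meeting near their junction. Each additional period contributes $2n-2$ parameters, two marked points and $2n$ equations. The resulting space therefore has dimension at least $\dim\operatorname{Hdg}(\beta)+2n-2$. Its central fibre has dimension $2n-2$, so it is open over $\operatorname{Hdg}(\beta)$.

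On a nearby generic member $X'$ we obtain a $(2n-2)$-dimensional family of stable maps sweeping out a divisor. Each map has at least $a$ components. None of them is contracted, and each has degree at most that of $\beta$. By semicontinuity, the space of all stable maps to $X'$ has dimension at most $2n-2$ near $u$. So our family contains an open piece of a component of that space.

By Lemma 3.2(a), the components of a generic map in the family cover generic rulings. None is a multiple cover, and the two sides of each node are different points of $P$. Otherwise we could move the branch points or the node while fixing the rulings, which would give extra parameters.

Thus generic members of $\mathfrak M_\beta$ have arbitrarily long chains of rulings of bounded degree. These are walks in a finite subgraph of $\mathcal G$, which therefore contains a closed walk. ∎

**Lemma 3.5.** *Let $\beta$ be good. There are constants $e,\delta>0$, depending only on $\Gamma\beta$, with the following property. Let $\Pi$ be a plane with $\beta\in\Pi_{\mathbb Q}$ and $|\operatorname{disc}\Pi|>\delta$. Then a very general $X\in\mathfrak M_\beta$ with $\Pi\subset\mathrm{NS}(X)$ has a pure necklace of class $e\beta$.*

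*Proof.* The necklace on a generic member is pure. It is described by finitely many $\mathbb P^1$-bundles and dominant correspondences. These spread out, after base change, over a dense Zariski open subset of $T_\beta$. The complement of this subset has finitely many divisorial components. If $\Pi$ fails the conclusion, it is isometric to the very general Picard lattice of one of these components. ∎

## 4. The first necklace

Let $f:Y\to S$ be a Lagrangian fibration of a projective hyperkähler manifold. Let $V$ be the union of the uniruled prime divisors that do not dominate $S$. There are finitely many of them, since smooth fibres contain no rational curves. Parts (a) and (b) of the next lemma adapt arguments of Hwang–Oguiso [HO] and Sawon [Sa].

**Lemma 4.1.** *(a) There is a closed set $S_0\supset\operatorname{Sing}S$ of codimension at least $2$ with the following property. For $b\notin S_0$, either $Y_b\subset V$, or $f$ has the local form $(w_1^m,w_2,\dots,w_n)$ along $Y_b$, for some $m\geq1$.*

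*(b) $V\neq\emptyset$.*

*(c) If a uniruled prime divisor dominates $S$, its generic ruling has at least two points mapping into $V$.*

*Proof.* (a) Let $b$ be a general point of a divisorial component $\{z_1=0\}$ of the discriminant. Then $(z_2,\dots,z_n)\circ f$ is a submersion along $Y_b$. Its level set is smooth with trivial canonical bundle, and contains $Y_b$ as a connected principal divisor.

Suppose $(Y_b)_{\rm red}$ is reducible or non-normal. By adjunction, on the normalization of each component, $-K$ is $\mathbb Q$-linearly equivalent to a nonzero effective divisor. Each component is then uniruled, by Miyaoka–Mori. Since $b$ is general, $Y_b\subset V$.

Otherwise $Y_b=mG$ with $G$ normal. The Hamiltonian vector fields of $z_2,\dots,z_n$ are pointwise independent and preserve $\operatorname{Sing}G$, which has dimension at most $n-2$. So $G$ is smooth, and this gives the local form.

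(b) Suppose $V=\emptyset$. Let $L$ be the pull-back of a very ample line bundle on $S$, and let $Y'$ be the intersection of $n-1$ general members of $|L|$. It is smooth and fibred over a curve that avoids $S_0$. By (a), the reduced fibres define a subbundle $F\subset T_{Y'}$. The form $\sigma$ gives a filtration by subbundles
$$(L^{-1})^{\oplus(n-1)}\subset F\subset T_{Y'}\subset T_Y|_{Y'},$$
whose last quotient is $L^{\oplus(n-1)}$.

The classes $c_1(L)$ and $c_1(T_{Y'}/F)$ are rational multiples of the fibre class. So is the class of the remaining line bundle quotient, because $c_1(Y)=0$. Hence $c_2(Y)L^{n-1}H^{n-1}=0$ for ample $H$. But $\int c_2\,\alpha^{2n-2}=c\,q(\alpha)^{n-1}$ with $c>0$, so this number is a positive multiple of $q(L,H)^{n-1}$. This is a contradiction.

(c) The set $f^{-1}(S_0)$ is null, since each of its $(2n-2)$-dimensional components is fibred in $n$-dimensional isotropic varieties. So the generic ruling $R$ avoids it. Also, $R$ meets smooth fibres and is not contained in one.

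Let $Y_R$ be the normalized pull-back of $Y$ to $R$. It is smooth over every point of $R$ that does not map into $V$. Indeed, $z_1|_R$ has an $m$-th root there, because $R$ maps to $Y$.

If at most one point maps into $V$, we obtain a polarized abelian scheme over $\mathbb A^1$, which must be constant. Then $Y_R$ is birational to $A\times\mathbb P^1$, with $A$ an abelian variety. The pull-back of $\sigma$ comes from $A$ and vanishes on the fibres, so it is zero. This is impossible, because the image of $Y_R$ in $Y$ has dimension $n+1$. ∎

**Proposition 4.2.** *There is a good class.*

*Proof.* We use a manifold with two fibrations, as in [KLV]. By Meyer's theorem there are isotropic vectors $x,y\in\Lambda$ with $q(x,y)\ne0$. Their orthogonal complement $K$ has rank at least $3$. For a large prime $p>w_0$, choose $a\in K\setminus pK$ with $p\mid q(a)$. The vector
$$y'=py+a-\frac{q(a)}{2p\,q(x,y)}\,x$$
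is isotropic, $p$-integral, and independent of $x$ modulo $p$. Also $q(x,y')=p\,q(x,y)$. So $p$ divides $q$ on the plane $\Pi=\Lambda\cap\langle x,y'\rangle_{\mathbb Q}$, and $\Pi$ is wall-free.

Take $Y$ with $\mathrm{NS}(Y)=\Pi$. Its two isotropic boundary rays $\ell_1,\ell_2$ are nef and define fibrations $f_1,f_2$. The corresponding divisors $V_1,V_2$ are nonempty by Lemma 4.1(b). A component of $V_i$ is orthogonal to $\ell_i$, hence proportional to $\ell_i$, and hence dominates the base of the other fibration.

By Lemma 4.1(c), every generic ruling of $V_1$ has junctions with $V_2$ at two distinct points, and conversely. So there is an infinite alternating walk in a finite subgraph of $\mathcal G$. It contains a necklace of class $a_1\ell_1+a_2\ell_2$ with $a_1,a_2>0$. Apply Lemma 3.4. ∎

## 5. Existence of uniruled divisors

**Proposition 5.1.** *Every $h\in\Lambda$ with $q(h)>0$ is good.*

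*Proof.* Let $\beta\in\Lambda$ be good, and put $a=q(h)$ and $c=q(\beta)$. Choose a large prime $p\equiv-1$ modulo $8\cdot\max(a,c,w_0)!$. By quadratic reciprocity, the numbers $a,c,1,\dots,w_0$ are squares modulo $p$, and $-1$ is not.

The lattice $h^\perp\otimes\mathbb Z_p$ is unimodular of rank at least $4$, so it represents every element of $\mathbb Z_p$. Hence some $x\in\Lambda\otimes\mathbb Z_p$ satisfies
$$q(x)=c,\qquad v_p\big(q(x,h)^2-ac\big)=1.$$
For large $p$, strong approximation for the spin group and Witt's theorem show that $\Gamma\beta$ is dense in $\{x\in\Lambda\otimes\mathbb Z_p:q(x)=c\}$. So some $\beta'\in\pm\Gamma\beta$ satisfies the same two conditions, together with $q(\beta',h)>0$.

Since $p>ac$, the saturation $\Pi$ of $\langle h,\beta'\rangle$ is a plane. The prime $p$ divides its discriminant exactly once, so $\Pi$ is anisotropic. On $\Pi$ we have $a\,q(x)\equiv q(x,h)^2\pmod p$, so $\Pi$ is wall-free.

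By Pell's equation and (T1), some $\gamma\in\Gamma$ preserves $\Pi$ and acts on it with positive eigenvalues different from $1$. For large $i$, the class $h$ lies strictly between $\gamma^i\beta'$ and $\gamma^{-i}\beta'$.

On a very general $X\in\mathfrak M_h$ with $\mathrm{NS}(X)=\Pi$, both of these classes are ample. Since $p$ is large, Lemma 3.5 gives pure necklaces on both rays. Lemmas 3.3 and 3.4 now show that $h$ is good. ∎

**Proof of Theorem A.** Let $h$ be ample on $X$. By Proposition 5.1 and Lemma 3.2(b), a positive multiple of $h$ lies in $\mathcal R(X)$. Each $r_E$ is a positive rational multiple of $[E]$, and $\operatorname{Pic}X=\mathrm{NS}(X)$. ∎

We also need a uniform version.

**Proposition 5.2.** *If $b_2\ge7$, there is an integer $m\ge1$ such that $m\beta\in\mathcal R(X)$ for all $X\in\mathfrak M$ and all ample $\beta\in\mathrm{NS}(X)$.*

*Proof.* Applying Meyer's theorem twice, we find an even lattice $\Lambda'=U\oplus U\oplus K\subset\Lambda_{\mathbb Q}$ commensurable with $\Lambda$. Here $U$ is the hyperbolic plane. It suffices to treat classes $\beta$ that are primitive in $\Lambda'$.

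Eichler's criterion (see [MO, §1]) says that the $O(\Lambda')$-orbit of a primitive vector is determined by $q(\beta)$ and the class of $\beta/\operatorname{div}\beta$ in the discriminant group. Hence there are finitely many $\Gamma$-orbits of each square. Moreover, every $O(\Lambda')$-orbit meets $U\oplus K$, so $\beta^\perp$ contains a copy of $U$. By the proof of Theorem A, we may discard finitely many $\Gamma$-orbits and assume that $q(\beta)$ is large.

Choose a primitive vector $w$ in this copy of $U$ with $q(w)=2-q(\beta)$. The classes $\beta_\pm=\beta\pm w$ have square $2$, and their product is $\mu=2q(\beta)-2$.

Every negative value $-t$ of $x^2-\mu xy+y^2$ satisfies $t\ge\mu-2$. To see this, take a solution $x\ge y>0$ with $x+y$ minimal. The other root $\mu y-x$ is positive, hence at least $x$. Evaluating the quadratic at $y$ then gives $(2-\mu)y^2+t\ge0$.

The lattice $\langle\beta_+,\beta_-\rangle$ has index $2$ in its saturation in $\Lambda'$. So for large $q(\beta)$, the plane $\Pi=\Lambda\cap\langle\beta,w\rangle_{\mathbb Q}$ is wall-free and has large discriminant.

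The classes $\beta_\pm$ lie in finitely many $\Gamma$-orbits. By Lemma 3.5, after repeating necklaces, a very general $X\in\mathfrak M_\beta$ with $\mathrm{NS}(X)=\Pi$ has pure necklaces of classes $e\beta_\pm$, with $e$ independent of $\beta$. Lemma 3.3 gives a tree of class $2e\beta$. Apply Lemma 3.2(b). ∎

## 6. How fast a uniruled divisor can move

Let $h$ be ample on $X$. Let $\mathcal X\to\operatorname{Hdg}(h)$ be the universal polarized family over a small ball, with $X_0=X$ and relative symplectic form $\sigma_s$. Embed the fibres in $\mathbb P^M$ by a multiple of $h$, and measure degrees in this embedding.

**Theorem 6.1.** *Let $K\subset X$ be a closed set containing all uniruled divisors of $X$, and let $\mathcal U$ be a neighbourhood of $K$ in $\mathcal X$. There is $c>0$ with the following property. Suppose that $|s|\le c\,d^{-3/2}$, and that $X_s$ has a tree of degree at most $d$ whose class is proportional to $h$. Then every divisor $E\subset X_s$ that contributes a ruling to this tree lies in $\mathcal U$.*

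Write $\mathbb B_r$ for the ball of radius $r$ in $\mathbb C^{2n}$. We first prove an inequality for a single rational curve.

**Lemma 6.2.** *Let $u$ be a non-constant holomorphic map from $\mathbb P^1$ to a manifold containing $\overline{\mathbb B}_3$ as a coordinate ball. For every $z_0\in\mathbb C$,*
$$\int_{u^{-1}\mathbb B_1}\frac{|u'(z)|}{|z-z_0|}\,dA\le C_n\int_{u^{-1}\mathbb B_3}|u'|^2\,dA .$$

*Proof.* Let $\mathsf A$ be the integral on the right. We may assume that $u$ meets $\mathbb B_1$. Then $\mathsf A\ge c_n>0$, by Lelong's lower bound for the area of an analytic set. Put $\zeta=\log(z-z_0)=\tau+i\theta$. The left side becomes $\int_{u^{-1}\mathbb B_1}|u_\zeta|\,d\tau\,d\theta$. We sort the circles $\tau=\text{const}$ into two kinds.

Suppose the image of a circle meets $\mathbb B_1$ and leaves $\mathbb B_2$. Its length inside $\mathbb B_2$ is at least $1$, and so is at most its own square. By Cauchy–Schwarz, such circles contribute at most $2\pi\mathsf A$.

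The other circles that matter map into $\mathbb B_2$. Consider the maximal intervals of $\tau$ on which the circles map into $\mathbb B_3$. Let $l$ be the number of these intervals that contain a circle mapping into $\mathbb B_2$.

On such an interval $I$, Cauchy's estimates for the Laurent coefficients give $|u_\zeta|\le C_ne^{-\operatorname{dist}(\tau,\partial I)}$ whenever the distance is at least $1$. On the rest of $I$ we use $|u_\zeta|\le1+|u_\zeta|^2$. So these intervals contribute at most $C_nl+\mathsf A$.

Finally, choose a circle mapping into $\mathbb B_2$ in each of these intervals. The annulus between two consecutive chosen circles contains a point with $|u|=5/2$. By Lelong's bound, the annulus has area at least $c_n$ in the ball of radius $1/2$ about that point. Hence $l\le1+C_n\mathsf A\le C_n'\mathsf A$. ∎

*Proof of Theorem 6.1.* We may assume that $d$ is large. Constants $C$ are independent of $d$, $s$ and the tree.

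**Step 1: a family of divisors.** Let $\Delta$ be a disc of fixed small radius, centred at $0$, in the complex line through $0$ and $s$. Let $t$ be a unit-speed coordinate on it.

By Lemma 3.1(b) and properness of the space of stable maps, a component of the universal curve over $\Delta$ sweeps out an irreducible hypersurface $\mathcal D\subset\mathcal X|_\Delta$ that contains $E$ and dominates $\Delta$. Every component of every fibre $D_t$ is uniruled, with rulings of degree at most $d$. In particular $D_0\subset K$.

For all but countably many $t$, the divisor $D_t$ is reduced, and each of its rulings $u:\mathbb P^1\to X_t$ deforms with $t$ inside $\mathcal D$. The second claim is Sard's theorem, applied to the smooth strata of the relative space of morphisms to $\mathcal D$. So there is a holomorphic section $\xi$ of $u^*T_{\mathcal X|_\Delta}$ that lifts $\partial_t$ and is tangent to $\mathcal D$.

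We claim that
$$\deg D_t\le C^d.\tag{1}$$
The $(M+1)$-tuples of polynomials of degree at most $d$ that satisfy the equations of $X_t$ form an affine algebraic set in $\mathbb C^{(M+1)(d+1)}$. It is cut out by equations of bounded degree. By Bézout, its components $A_i$ have total degree at most $C^d$. Each component of $D_t$ is the closure of the image of some $A_i\times\mathbb C$ under evaluation. It therefore has degree at most $(d+1)^{2n-1}\deg A_i$. This proves (1) for reduced fibres, and hence for all fibres.

**Step 2: a differential inequality.** Put $\sigma_{\rm st}=dz_1\wedge dz_2+\dots+dz_{2n-1}\wedge dz_{2n}$. Choose finitely many relative Darboux charts whose central fibres miss $K$. After rescaling, $\sigma_t$ is a fixed multiple of $\sigma_{\rm st}$ in each chart, and for small $s$ every point of $X_s\setminus\mathcal U$ is the centre of a ball of radius $3$ in one of them.

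Work in one such chart. Choose a smooth $(1,0)$ vector field $\Theta$ on $\mathcal X|_\Delta$ that lifts $\partial_t$ and equals the coordinate field in the chart. Its derivatives can be bounded independently of the direction of $\Delta$.

Let $\varphi$ be an affine map with $\varphi^*\sigma_{\rm st}=\kappa\,\sigma_{\rm st}$, where $\kappa>0$, and with $\varphi(\overline{\mathbb B}_6)$ inside the chart. Use $\varphi$ as coordinates, with standard Kähler form $\omega$. Fix a cutoff function $\chi\geq0$ that equals $1$ on $\mathbb B_1$ and is supported in $\mathbb B_2$. The function
$$F_\varphi(t)=\int_{D_t}\chi\,\omega^{2n-1}$$
is continuous. We claim that its distributional gradient satisfies
$$|\nabla F_\varphi(t)|\le C\,d\,\kappa^{-1}\int_{D_t\cap\mathbb B_6}\omega^{2n-1}.\tag{2}$$

At smooth points of $D_t$, let $\partial_t+v$ be the lift of $\partial_t$ that is tangent to $\mathcal D$ and has $v\perp D_t$. The theorems of Stokes and Fubini on $\mathcal D$ give $\partial_tF_\varphi=\int_{D_t}\partial\chi(v)\,\omega^{2n-1}$. So it suffices to bound the integral of $|v|$ over $D_t\cap\mathbb B_2$.

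On a ruling $u$, consider the smooth $(1,0)$-form
$$g\,dz=\sigma_t(\xi-\Theta,\,du).$$
It is defined on all of $\mathbb P^1$. Only $\Theta$ fails to be holomorphic, so $|\bar\partial(g\,dz)|\le C\,u^*\omega_{FS}$. Hence $\int|g_{\bar z}|\,dA\le Cd$. Since $g$ vanishes at infinity, the Cauchy–Pompeiu formula gives
$$|g(z)|\le\frac1\pi\int\frac{|g_{\bar z}(z_0)|}{|z-z_0|}\,dA(z_0).$$

The tangent hyperplane of $D_t$ is the $\sigma$-orthogonal of $u'$, and it contains $\xi-\Theta-v$. Therefore $|g|$ is a fixed multiple of $\kappa|v||u'|$. Lemma 6.2, rescaled by $2$, now gives
$$\int_{u^{-1}\mathbb B_2}|v|\,|u'|^2\,dA\le C\,d\,\kappa^{-1}\int_{u^{-1}\mathbb B_6}|u'|^2\,dA .$$

The compact group $Sp(n)$ acts transitively on complex hyperplanes. So on every hyperplane, $\omega^{2n-1}$ is the same positive multiple of $\omega\wedge(\sigma_{\rm st}\bar\sigma_{\rm st})^{n-1}$. On each component of $D_t$, the last factor is pulled back from the base of the ruling. Integrating the previous inequality over these bases proves (2).

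**Step 3: iteration.** Suppose that $x\in E\setminus\mathcal U$. Translate the chart so that $|x|=1$ and $\mathbb B_2$ lies in the chart. Let $\varepsilon>0$ be small. For $\frac12\le|a|\le\frac32$, choose $g_a\in Sp(n)$ with $g_ae_1=a/|a|$, and put
$$\varphi_a(z)=a+g_a\big(\varepsilon z_1,\ \varepsilon^{1/2}z_2,\ \varepsilon^{3/4}z_3,\dots,\varepsilon^{3/4}z_{2n}\big).$$
For these maps $\kappa=\varepsilon^{3/2}$. Write $F_a=F_{\varphi_a}$.

Let $J$ be the quaternionic structure, with $Je_1=e_2$. The norm defined by the coordinates $\varphi_a$ satisfies
$$\|\zeta\|_a\asymp\varepsilon^{-1}|\langle\zeta,a\rangle|+\varepsilon^{-3/4}|\zeta\wedge Ja|+\varepsilon^{-1/2}|\zeta| .$$
If $b\in\varphi_a(\mathbb B_6)$, then $|b-a|\le6\varepsilon^{1/2}$ and $|\langle b-a,a\rangle|\le9\varepsilon$. It follows that
$$\big||b|-|a|\big|\le C_1\varepsilon\qquad\text{and}\qquad\|\cdot\|_b\asymp\|\cdot\|_a,$$
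with constants independent of $\varepsilon$.

So $\varphi_a(\mathbb B_6)$ is covered by a bounded number of sets $\varphi_b(\mathbb B_1)$ with such centres $b$. Inequality (2) becomes
$$|\nabla F_a|\le C\,d\,\varepsilon^{-3/2}\sum_bF_b .$$
Also $F_a(0)=0$, because the chart misses $D_0$.

Take $\varepsilon=1/(2C_1d)$. For $0\le i\le d$, set
$$G_i(r)=\sup\big\{F_a(t):\ \big||a|-1\big|\le iC_1\varepsilon,\ |t|\le r\big\}.$$
Then $G_i(r)\le Cd^{5/2}\int_0^rG_{i+1}$ for $i<d$, and $G_d\le C^d$ by (1). Therefore
$$G_0(|s|)\le C^d\,\frac{(Cd^{5/2}|s|)^d}{d!}\le\big(C'd^{3/2}|s|\big)^d .$$
On the other hand, $x\in D_s$, so Lelong's bound gives $G_0(|s|)\ge F_x(s)\ge c_n>0$. This is a contradiction when $d^{3/2}|s|$ is small enough. ∎

## 7. Transcendental rank at least four

**Theorem 7.1.** *If $X$ is projective, $b_2\ge7$ and $\rho(X)\le b_2-4$, then $X$ contains infinitely many uniruled prime divisors.*

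*Proof.* Suppose there are only finitely many, and let $K$ be their union. Fix an ample class $h$. Choose a neighbourhood $\mathcal U\subset\mathcal X$ that deformation retracts onto $K$. The group $H_{4n-2}(K)$ is generated by the components of $K$. So every divisor of $X_s$ contained in $\mathcal U$ has its class in $\mathrm{NS}(X)$.

**A close Noether–Lefschetz divisor.** The lattice $T=\mathrm{NS}(X)^\perp$ has rank at least $4$, and $v\mapsto q(\sigma,v)$ embeds it in $\mathbb C$. Fix a Euclidean norm on $\Lambda_{\mathbb R}$. By the pigeonhole principle, there are infinitely many primitive $v\in T$ with
$$|q(\sigma,v)|\le C|v|^{-1}.$$
Such a $v$ lies within $O(|v|^{-1})$ of the negative definite space $H^{1,1}(X,\mathbb R)\cap h^\perp$. So $-q(v)\asymp|v|^2$, and the saturation $\Pi$ of $\langle h,v\rangle$ is a plane whose discriminant tends to infinity with $|v|$.

Consider the holomorphic function $s\mapsto q(\sigma_s,v)/|v|$ on $\operatorname{Hdg}(h)$. Its value at $0$ is $O(|v|^{-2})$. Its differential at $0$ is bounded below, by local Torelli, and its second derivatives are bounded. So it has a zero with
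$$|s|\le C|v|^{-2}.$$
Move $s$ slightly so that it is very general in the zero set. Then $\mathrm{NS}(X_s)=\Pi$. By Proposition 5.1 and Lemma 3.5, $X_s$ has a pure necklace of class $eh$, with $e$ independent of $v$.

**A tree of degree $O(|v|)$.** The harmonic representative of $v$ on $X_s$ has sup norm $O(|v|)$. So $lh+v$ and $lh-v$ are ample for some integer $l=O(|v|)$. Applying Proposition 5.2 to both classes and adding, we get
$$2ml\,h=\sum_i r_{E_i},$$
with $O(|v|)$ terms, not all proportional to $h$.

Delete the terms proportional to $h$. There remain $\nu\geq1$ terms, whose sum is still a multiple of $h$. Their divisors $E_1,\dots,E_\nu$ have classes in $\Pi\setminus\mathbb Qh$, and hence outside $\mathrm{NS}(X)$.

Take a chain of $2\nu$ periods of the necklace, and choose $\nu$ pairwise non-adjacent rulings in it. Since $q(h,E_i)>0$, we can attach a generic ruling of $E_i$ to the $i$-th chosen ruling along a junction. If the attaching point is a node of the chain, we insert a contracted $\mathbb P^1$ there. The result is a tree of degree $d=O(|v|)$ whose class is proportional to $h$.

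Now $d^{3/2}|s|=O(|v|^{-1/2})$ tends to $0$. Theorem 6.1 gives $E_1\subset\mathcal U$ for large $|v|$. This contradicts $[E_1]\notin\mathrm{NS}(X)$. ∎

## 8. Large Picard number

**Lemma 8.1.** *If a projective $X$ has only finitely many uniruled prime divisors, then $W(X)$ has finite index in $O(\mathrm{NS}(X))$.*

*Proof.* Birational self-maps of $X$ are isomorphisms in codimension one, so they permute these divisors. By Theorem A, the divisors span $\mathrm{NS}(X)_{\mathbb Q}$. Hence $\operatorname{Bir}(X)$ acts on $\mathrm{NS}(X)$ through a finite group. Apply (T4). ∎

The next proof twists a fibration, an idea of Bogomolov–Tschinkel [BT]. We combine it with Nikulin's theorem [Ni]: in each rank at least $3$, up to scaling, only finitely many hyperbolic lattices have a reflection subgroup of finite index in their orthogonal group.

**Theorem 8.2.** *If $X$ is projective, $\rho(X)\ge3$ and $\mathrm{NS}(X)$ is isotropic, then $X$ contains infinitely many uniruled prime divisors.*

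*Proof.* Walls have bounded square, so only finitely many of them cross the segment from a general ample class to a rational isotropic class on the boundary of the positive cone. By (T2) and (T3), we may therefore pass to a birational model with a Lagrangian fibration $f:X\to S$. Let $\ell$ be its primitive isotropic class. Let $\eta$ be a multiple of a Fubini–Study form on $S$ with $[f^*\eta]=\ell$.

By Soldatenkov–Verbitsky [SV], for every $t\in\mathbb C$ the form $\sigma_t=\sigma+t f^*\eta$ is the symplectic form of a Kähler complex structure $X_t$, for which $f$ is still holomorphic.

**Maps between twists.** Choose a multisection $\Sigma$ of degree $d_0$. For $N=1+ld_0$, define
$$\psi(x)=x+l\sum_{y\in\Sigma\cap f^{-1}f(x)}(x-y).$$
This is a rational self-map of $X$ over $S$, and it is finite étale over a dense open set $S^\circ$. The form $\psi^*\sigma$ is a multiple of $\sigma$. Since $d\psi$ multiplies vertical translation fields by $N$, we have $\psi^*\sigma=N\sigma$.

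Hence $\psi^*\sigma_{Nt}=N\sigma_t$, so $\psi$ is holomorphic as a map $X_t\to X_{Nt}$ over $S^\circ$. The boundary of its graph has real dimension at most $4n-2$, since it is analytic for the original complex structure. By Shiffman's extension theorem [Sh], the closure of the graph is analytic in $X_t\times X_{Nt}$. So $\psi:X_t\dashrightarrow X_{Nt}$ is meromorphic and generically finite.

**Choice of the twist.** Let $T=\mathrm{NS}(X)^\perp$. Choose $0\ne a\in T$ so divisible that the Eichler transvection
$$\gamma_a(x)=x+q(x,a)\ell-q(x,\ell)a-\tfrac12q(a)q(x,\ell)\ell$$
lies in $\Gamma$. It sends $[\sigma]$ to $[\sigma_{t_0}]$, where $t_0=q(\sigma,a)$. By (T1), $X_{t_0}$ is bimeromorphic to $X$.

Put $Y_N=X_{t_0/N}$. Its period is the image of $[\sigma]$ under the rational isometry $\gamma_{a/N}$. So $Y_N$ is projective, with $\rho(Y_N)=\rho(X)$. We have constructed a dominant rational map $Y_N\dashrightarrow X$.

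For $x\in\mathrm{NS}(Y_N)$, the class $x+q(x,\ell)a/N$ is orthogonal to $\sigma$, and hence to $T$. Fix $a'\in T$ with $q(a,a')\neq0$. Pairing with $a'$ shows that $N$ divides $q(x,\ell)\,q(a,a')$. Thus the primitive vector $\ell\in\mathrm{NS}(Y_N)$ has divisibility at least $N/|q(a,a')|$ in that lattice. It follows that $|\operatorname{disc}\mathrm{NS}(Y_N)|\to\infty$.

**Conclusion.** Suppose $X$ has only finitely many uniruled prime divisors. Then so does each $Y_N$. By Lemma 8.1 and Nikulin's theorem, the lattices $\mathrm{NS}(Y_N)$ are finite in number up to scaling.

Their orthogonal groups are infinite, so $W(Y_N)\neq1$. Each of them therefore contains a primitive vector $x$ whose reflection preserves $\Lambda$. This forces $0<|q(x)|\le2|\operatorname{disc}\Lambda|$, which bounds the scaling factor. So the discriminants are bounded, a contradiction. ∎

**Proof of Theorem B.** If $\rho\ge5$, then $\mathrm{NS}(X)$ is isotropic by Meyer's theorem, and Theorem 8.2 applies. If $\rho\le b_2-4$, Theorem 7.1 applies. For $b_2\ge8$ these two cases are exhaustive. For $b_2=7$, the two theorems leave only anisotropic $\mathrm{NS}(X)$ of rank $4$.

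It remains to treat this case for generalized Kummer type, with $n\ge2$. Suppose there are only finitely many uniruled prime divisors. By Lemma 8.1 and anisotropy, $W(X)$ has a compact fundamental polytope in hyperbolic 3-space. The three walls at a vertex generate a finite Coxeter group, whose diagram is a forest. So two of their primitive roots $x_1,x_2$ are orthogonal.

By [Yo], $q(x_i)=-2(n+1)$, and $n+1$ divides $\operatorname{div}x_i$. The discriminant group of $\Lambda$ is cyclic, so the classes $x_i/(n+1)$ generate the same subgroup of order $n+1$. Hence, for some $u$ prime to $n+1$,
$$0=\frac{q(x_1,x_2)}{(n+1)^2}\equiv\frac{-2u}{n+1}\pmod{\mathbb Z}.$$
This is impossible, because $n+1\ge3$. ∎
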